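\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\En}{\mathcal E}
\newcommand{\calS}{\mathcal S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PD}{\mathrm{PD}}

\begin{document}
\begin{center}
{\large\bf The Poisson--Dirichlet law governs the long loops of the\\ Lorentz mirror model in dimension three and higher}\\[1em]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the Lorentz mirror model on the torus $(\ZZ/n\ZZ)^d$, $d\ge3$, at a small fixed density of mirrors. We prove that the lengths of its long loops, divided by the number of edges, converge in law to $\mm\cdot\PD(1/2)$, where $\mm>0$ is the probability that a ray in $\ZZ^d$ never closes. This confirms, for a loop soup with purely local randomness, the prediction that macroscopic loops are in equilibrium for the uniform split--merge chain. The proof combines an energy inequality for random Eulerian pairings with renormalization and an entropy argument.
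\end{abstract}

\section{Introduction}
Let $d\ge3$, $p\in(0,1)$ and $V=n^d$. In the \emph{Lorentz mirror model} each site of $(\ZZ/n\ZZ)^d$ is, independently, a \emph{scatterer} with probability $p$. The $2d$ edges at a scatterer are split into $d$ pairs uniformly at random. At any other site opposite edges are paired. A ray entering a site along an edge leaves along its partner. The rays thus partition the $dV$ edges into loops, whose lengths we list as $\ell_1\ge\ell_2\ge\cdots$. The same rules apply on $\ZZ^d$, and $\mm(p)$ denotes the probability that the ray through a given edge of $\ZZ^d$ is infinite.

Two passages through a scatterer can be reconnected in two other ways, both as likely as the original one. If the passages lie on different loops, both ways merge them. If they lie on one loop, one way splits it and the other reverses an arc. If the long loops were perfectly mixed, their lengths would therefore follow the uniform split--merge chain of Diaconis, Mayer-Wolf, Zeitouni and Zerner \cite{DMZZ}, with half of the splits suppressed. The equilibrium of that chain is $\PD(1/2)$. Here $\PD(\theta)$ is the law of the decreasing rearrangement of $U_1,(1-U_1)U_2,\dots$, with independent $U_i\sim\mathrm{Beta}(1,\theta)$.

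This line of reasoning appears in \cite{GUW,GLU}. Nahum, Chalker, Serna, Ortu\~no and Somoza \cite{NCSOS} predicted the Poisson--Dirichlet law for general three-dimensional loop soups. For the mirror model the prediction reads as follows.

\begin{conjecture}\label{conj}
If $\mm(p)>0$, then $(\ell_i/dV)_{i\ge1}$ converges in law to $\mm(p)\cdot\PD(1/2)$.
\end{conjecture}

We prove the conjecture for every $d\ge3$ and all small $p$, and we show along the way that $\mm(p)\to1$ as $p\to0$. The precise statement is Theorem \ref{main}. The obstacle is that the split--merge rates depend on how the loops lie in space, and a ray is deterministic given the mirrors. We proceed in three steps.
\begin{enumerate}
\item We stop the rays at a box of polylogarithmic size and show that those which reach it form a well-connected network, even after any two of them are deleted (Theorem \ref{net}). The tool is an energy inequality valid on every graph (Lemma \ref{energy}).
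\item We show that almost every long ray reaches this box, so that loops of intermediate length are negligible (Theorem \ref{meso}).
\item We cut the long loops into pieces of length $o(V)$ and show that the number of contacts between two pieces is asymptotically proportional to the product of their lengths (Theorem \ref{contacts}).
\end{enumerate}
Reversibility of the reconnection move then identifies the limit.

Uniqueness of the invariant law of the split--merge chain was proved in \cite{DMZZ} for $\theta=1$; see \cite{GUW} for $\theta\le1$. Schramm \cite{Sch} obtained $\PD(1)$ for the interchange process on the complete graph. Bj\"ornberg, Kotowski, Lees and Mi\l o\'s \cite{BKLM} obtained $\PD(1/2)$ for its unoriented version. In finite dimension, Betz and Ueltschi \cite{BU} treated permutations with annealed positions, and Benassi and Ueltschi \cite{BeU} computed certain loop correlations in a wire model. Elboim and Sly \cite{ES} found infinite cycles in the interchange process for $d\ge5$, and ordering of the quantum Heisenberg ferromagnet in $d\ge3$ is announced in \cite{OAI}.

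The mirror model goes back to Ruijgrok and Cohen \cite{RC}. The closest result is due to Elboim, Gloria and Hern\'andez \cite{EGH}: for $d\ge4$ and small $p$, most rays are diffusive and do not close before time $e^{\log^2(1/p)}$. The positivity of $\mm(p)$ for $d\ge3$ and small $p$ is stated there as a conjecture. For the planar problem see \cite{Z}.

Several of our devices are borrowed. The harmonicity behind Lemma \ref{energy} is a consequence of the BEST theorem \cite{AB}, whose link with random walks is used in \cite{LJ,HLT}; we give a direct proof. Cutting loops at marked points is, to our knowledge, also central to \cite{OAI}. Our dyadic trees of bad boxes follow Sznitman's scheme, as in \cite{Rath}. Section \ref{s5} uses a variance bound of the type in \cite{KV}, an entropy pigeonhole as in \cite{Tao}, and local surgery in the spirit of \cite{LS}.

The smallness of $p$ is used only in Theorem \ref{net}. Conjecture \ref{conj} for larger $p$ remains open.

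\section{Random pairings and the mirror model}
\subsection{Preliminaries and the energy inequality}
Let $\Gamma$ be a finite multigraph with a set $O$ of \emph{absorbing} vertices. Suppose that the other vertices have even degree and carry independent uniform pairings of their half-edges. A pair is called a \emph{passage}. Following the passages decomposes $\Gamma$ into \emph{paths}, which run from $O$ to $O$, and \emph{free loops}, which avoid $O$. To \emph{cut} an edge is to subdivide it by a new absorbing vertex.

Suppose that we reveal all free loops, and some paths traced from chosen half-edges at $O$. The pairing of the remaining graph $H$ is then uniform among the pairings of $H$ that have no free loop. For a function $\psi$ on vertices and a set $X$ put
\[
\En_H(\psi;X)=\sum_{v\in X}\ \sum_{\text{edges }vw\text{ of }H}(\psi(v)-\psi(w))^2 ,
\]
and omit $X$ when it contains all vertices.

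\begin{lemma}\label{energy}
Let $H$ carry a uniform pairing without free loops, and let $U$ be a set of half-edges at $O$. For $v\notin O$ let $\deg_H(v)\psi(v)$ be the expected number of passages at $v$ of the path starting with $u$, summed over $u\in U$. Put $\psi=0$ on $O$ and at isolated vertices. Then $\En_H(\psi)\le4|U|$.
\end{lemma}

\begin{proof}
Orient each path by a fair coin and condition on the resulting orientation of the edges. The number of paths is fixed, so the pairing is now uniform among those that match incoming with outgoing edges and have no free loop. Let $\chi(e)$ be the conditional probability that the path through $e$ starts in $U$.

Fix $v\notin O$ and condition on the pairings elsewhere. Call an incoming edge of $v$ fresh if its trail, traced backwards, reaches $O$ before $v$. Permuting the fresh edges preserves the absence of free loops. So the fresh edge from which a given outgoing edge descends is uniformly distributed. Hence $\chi$ takes a common value $\varphi(v)$ on the outgoing edges of $v$. By conservation, $\varphi(v)$ is also the mean of $\chi$ over the incoming edges. Therefore
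\[
\sum_{e\text{ into }v}(\chi(e)-\varphi(v))^2=\sum_{e\text{ into }v}\chi(e)^2-\sum_{e\text{ out of }v}\chi(e)^2 .
\]
Put $\varphi=0$ on $O$. Summing over $v$ gives
\[
\sum_e(\chi(e)-\varphi(\text{head of }e))^2=\sum_{e\text{ out of }O}\chi(e)^2\le|U| .
\]
We have $\chi(e)=\varphi(\text{tail of }e)$ unless $e$ starts in $U$, and $0\le\varphi\le1$. So $\En_H(\varphi)\le4|U|$. The average of $\varphi$ over the orientation is $\psi$, and $\En_H$ is convex.
\end{proof}

\subsection{The graph of scatterers}
Let $G$ be the graph whose vertices are the scatterers and whose edges join consecutive scatterers on a lattice line. Given $G$, the mirror model is a uniform pairing of $G$. Until the end of Section \ref{s3}, $c$ and $C$ are positive constants depending only on $d$, the density $p$ is small, and $n$ is large in terms of $p$. Put
\[
R=\lceil\log^4(1/p)\rceil,\qquad L=\lceil R/p\rceil,\qquad N=pL^d,\qquad h=\lfloor c_1\log(1/p)\rfloor ,
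\]
where $c_1=c_1(d)$ is small. Divide each coordinate circle into $\lfloor n/L\rfloor$ intervals with lengths in $[L,2L]$. The products of these intervals are the \emph{cells}. They form a torus, which we give the sup distance. Let $\Lambda(x,r)$ denote the set of cells within distance $r$ of $x$, and also the box of sites they cover. Write $x^+=\Lambda(x,1)$.

A cell $x$ is \emph{typical} if the following hold.
\begin{itemize}
\item[(T1)] Every interval of $\lceil\sqrt R/p\rceil$ sites on a line in $\Lambda(x,3)$ contains between $\sqrt R/2$ and $2\sqrt R$ scatterers.
\item[(T2)] If the scatterers of $x^+$ are divided into sets $Z,Z'$, then at least $(c/R)\min(|Z|,|Z'|)$ edges join $Z$ to $Z'$ inside $x^+$.
\item[(T3)] For all but $p^{1/2}N$ scatterers of $x^+$, the ball of radius $h$ in $G$ induces a tree.
\end{itemize}
By (T1), these balls lie in $\Lambda(x,2)$, and each cell of $\Lambda(x,3)$ has between $cN$ and $CN$ scatterers. Typicality depends only on the scatterers in $\Lambda(x,3)$. The following a priori estimates are proved in the Appendix.

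\begin{proposition}\label{apriori}
(a) The probability that a cell is typical tends to $1$ as $p\to0$, uniformly in large $n$.

(b) Given $G$, let $y_1,\dots,y_k$ be typical cells at mutual distances at least $7$. With probability at least $1-\exp(-ckN/R^{322})$, at most $CkN/R^{161}$ loops visit a scatterer of $\bigcup y_i^+$.
\end{proposition}

For a function $\psi$ on the scatterers, let $\psi_x$ be its lower median on the cell $x$, or $0$ if $x$ has no scatterer. Put $\rho_0=C_0R^2/N$, with $C_0=C_0(d)$ large.

\begin{lemma}\label{cell}
Let $x$ be typical, and let $S$ be a set of edges of $G$, at most $N/R^2$ of which have an endpoint in $x^+$. Then
\[
(\psi_x-\psi_y)^2\le\rho_0\En_{G\setminus S}(\psi;x^+)\qquad\text{for all cells }y\subset x^+ .
\]
Moreover, the part of $G\setminus S$ inside $x^+$ has a \emph{giant component}, which misses at most $CN/R$ of the scatterers of $x^+$.
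\end{lemma}

\begin{proof}
A level between the two medians has at least $cN$ scatterers on each side. By (T2) it is crossed by at least $cN/R$ edges outside $S$. Integrating over the level and using Cauchy--Schwarz gives $|\psi_x-\psi_y|\,cN/R\le(CN\En_{G\setminus S}(\psi;x^+))^{1/2}$. By (T2) again, any union of components, or else its complement, has at most $CN/R$ vertices. This gives the second claim.
\end{proof}

\section{The network of paths}\label{s3}
Let $K=K(d)$ be a large integer, $r_j=K^j$, and $J=\lceil\log_2\log n\rceil$. Fix a cell $o$ and let $O$ be the set of scatterers in the \emph{anchor} $\Lambda(o,10r_J)$. The side of the anchor is at most a power of $\log n$. Let $F$ be the set of edges of $G$ on free loops. Let $\calS$ be the family of all sets obtained by adding at most two paths to $F$. Put $Q_x=\Lambda(x,2r_m)$, where $m$ is an integer parameter.

\begin{theorem}\label{net}
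For small $p$ one can assign to every set $S$ of edges of $G$ a set $W(S)$ of scatterers outside $O$ with the following properties. It is determined by $(G,S)$ and decreasing in $S$, and each of its vertices has an edge outside $S$. In (a) and (b), $\psi$ is any function vanishing on $O$, and $\En=\En_{G\setminus S}$.
\begin{itemize}
\item[(a)] For some number $\bar\psi$ we have $\sum_{v\in W(S)}(\psi(v)-\bar\psi)^2\le C_p\,n^2(\log n)^C\En(\psi)$.
\item[(b)] For each $\eps>0$ there is $\rho$, independent of $n$, such that for $v\in W(S)$
\begin{equation}\label{tied}
\psi(v)^2\le\rho\,\En(\psi;\{w:|w-v|\le\rho\})+\eps\,\En(\psi).
\end{equation}
\item[(c)] Call a cell $x$ \emph{$m$-regular} if $Q_x$ is disjoint from the anchor and meets $W(S)$ for every $S\in\calS$. The expected fraction of cells that are not $m$-regular is at most $\eps_m+o(1)$ as $n\to\infty$, where $\eps_m\to0$.
\item[(d)] The $\limsup_n$ of the expected fraction of lattice edges on free loops tends to $0$ as $p\to0$.
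\end{itemize}
\end{theorem}

\subsection{The cost of bad cells}
A cell $x$ is \emph{good} for $S$ if it satisfies the hypotheses of Lemma \ref{cell}, or if $x^+$ lies in the anchor. Otherwise it is \emph{bad}. The inequality of Lemma \ref{cell} holds for every good cell when $\psi$ vanishes on $O$. We first show that bad cells which are well connected to the anchor are unlikely.

\begin{proposition}\label{cost}
Fix $A=A(d)$. There is $\eps(p)$, tending to $0$ as $p\to0$, with the following property. Let $y_1,\dots,y_k$ be cells at mutual distances at least $7$. With probability at least $1-\eps(p)^k$, there is no $S\in\calS$ for which all $y_i$ are bad and
\begin{equation}\label{exposed}
\sum_i\psi_{y_i}^2\le A\rho_0\,\En_{G\setminus S}(\psi)\quad\text{for all $\psi$ vanishing on }O .
\end{equation}
\end{proposition}

\begin{proof}
The cells are typical independently. By Proposition \ref{apriori}(a) we may assume that half of them are. We condition on $G$, discard the others, and again call $k$ the number of cells. Let $X$ be the set of scatterers in $\bigcup y_i^+$. By Proposition \ref{apriori}(b) it suffices to bound the probability of the event $\mathcal A$ that such an $S$ exists and at most $CkN/R^{161}$ loops meet $X$. On $\mathcal A$ fix $S$. Put
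\[
t=\lceil kN/R^{160}\rceil,\qquad\eta=R^{-75},\qquad\delta=c_0R^{-3},
\]
where $c_0$ is a small constant.

\emph{A set on which all functions of low energy are small.} Call $\psi\ge0$ admissible if it vanishes on $O$ and $\En_{G\setminus S}(\psi)\le8t$. Start with $\psi^*=0$. As long as some admissible $\psi$ satisfies $\psi>\eta\ge\psi^*$ at more than $\delta kN/(10^4d)$ vertices of $X$, replace $\psi^*$ by $\max(\psi^*,\psi)$. This stops within $C/\delta$ steps. The energy of a maximum is at most the sum of the energies, so $\En_{G\setminus S}(\psi^*)\le CkNR^{-157}$. Let $X^*=\{v\in X\setminus O:\psi^*(v)\le\eta\}$.

We claim that the number $\nu$ of passages of $S$ at $X^*$ is at least $\delta kN$. By \eqref{exposed}, at least half of the indices $i$ satisfy
\[
\psi^*_{y_i}\le\eta/2\quad\text{and}\quad\En_{G\setminus S}(\psi^*;y_i^+)\le CNR^{-157}.
\]
Fix such an $i$. Since $y_i$ is bad and typical, more than $N/R^2$ edges of $S$ have an endpoint in $y_i^+$. If $\psi^*>\eta$ at fewer than $N/(4dR^2)$ scatterers of $y_i^+$, half of these edges have such an endpoint with $\psi^*\le\eta$. Otherwise, by (T2), every level in $(\eta/2,\eta)$ is crossed by at least $cN/R^3$ edges inside $y_i^+$. Averaged over the level, at most $C\eta^{-1}(N\cdot NR^{-157})^{1/2}=CNR^{-3.5}$ of them are outside $S$. In both cases $S$ has at least $cN/R^3$ half-edges at vertices of $y_i^+$ with $\psi^*\le\eta$. At most four half-edges of $S$ are at $O$. The claim follows if $c_0$ is small.

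\emph{An experiment.} Sample $t$ half-edges at $X$ independently and uniformly, and make one cut in each. The cuts create $2t$ new half-edges, which we call ends. Reveal the free loops of the cut graph. Then perform $\tau=\lfloor t/4\rfloor$ steps. In each step choose an unused end uniformly and reveal its path.

Before step $i$ there are at least $3t/2$ unused ends. Let $\psi^i$ be the function that Lemma \ref{energy} assigns to them in the unrevealed graph. Call step $i$ a success if its path has at least $\delta R^{160}/800$ passages at vertices of $X$ where $\psi^i\le\eta$. Given the past, the expected number of such passages is at most $C\eta kN/t$. So a success has conditional probability at most $C\eta/\delta$, and
\begin{equation}\label{few}
\PP(\text{at least $\tau/4$ successes})\le2^\tau(CR^{-72})^{\tau/4}.
\end{equation}

\emph{The experiment on $\mathcal A$.} Fix a configuration in $\mathcal A$. With probability at least $(c\delta)^t$, all sampled half-edges belong to the $\nu$ passages above. Condition on this. Then everything revealed lies in $S$, so every $\psi^i$ is admissible.

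Let $g=\lfloor\nu/(100t)\rfloor$. Call an end short if its path contains fewer than $g$ of the $\nu$ passages. An end can be short for two reasons. Another sample may fall within the next $g$ of these passages, which has probability at most $t(g+2)/\nu\le0.02$. Or the sample may lie on a loop with at most $g+1$ of them, or within $g$ of them from an end of one of the two paths. This has probability at most $C(g/\nu)kN/R^{161}\le C/R$. So with probability at least $1/2$, at most $t/5$ ends are short.

By the construction of $\psi^*$, at most $\delta kN/10^4$ passages at $X^*$ have $\psi^i>\eta$. Hence at most $t/5$ ends have a path with more than $g/2$ such passages. Every other end that is not short gives a success, since $g/2\ge\delta R^{160}/800$. Each step is then a success with conditional probability at least $1/2$. So there are at least $\tau/4$ successes with probability at least $1/3$.

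Comparing with \eqref{few} and using $\tau\ge t/5$, we get
\[
\PP(\mathcal A)\le6(CR^3)^t\,2^\tau(CR^{-72})^{\tau/4}\le(CR^{-0.6})^t .
\]
Since $t\ge k$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{net}}
Fix a set of edges $S$, write $\En=\En_{G\setminus S}$, and let $\psi$ vanish on $O$. Let $B_0$ be the set of bad cells, and put
\[
B_j=\{x:\ B_{j-1}\cap\Lambda(x,4r_j)\text{ has diameter}>100r_{j-1}\}.
\]
These sets increase with $S$. Put $\Psi_0(x)=\psi_x$. For $j\ge1$ let $y^*=y$ if $\dist(y,B_{j-1})>100r_{j-1}$, and $y^*=y+300r_{j-1}e_1$ otherwise. Let $\Psi_j(x)$ be the average of $\Psi_{j-1}(y^*)$ over $y\in x+r_{j-1}\{0,\dots,K-1\}^d$. Put $\rho_j=4^{-j}\rho_0$.

\begin{lemma}\label{scales}
If $K$ is large, the following hold for $x\notin B_j$.
\begin{itemize}
\item[(i)] If $|x-x'|\le r_j$, then $(\Psi_j(x)-\Psi_j(x'))^2\le\rho_j\En(\psi;\Lambda(x,8r_j))$.
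\item[(ii)] If $j\ge1$, $w\in\Lambda(x,3r_j)$ and $\dist(w,B_{j-1})>100r_{j-1}$, then
$(\Psi_j(x)-\Psi_{j-1}(w))^2\le CK^2\rho_{j-1}\En(\psi;\Lambda(x,8r_j))$.
\end{itemize}
\end{lemma}

\begin{proof}
For $j=0$, (i) is Lemma \ref{cell}. Let $j\ge1$ and $r=r_{j-1}$. A \emph{chain} is a sequence of cells with steps of length at most $r$. The smallest box $Z$ containing $B_{j-1}\cap\Lambda(x,4r_j)$ has diameter at most $100r$, and $y^*\notin Z$ for every $y\in\Lambda(x,3r_j)$. For two such cells with $|y-y'|\le r$, a chain of at most $C$ steps joins $y^*$ to $y'^*$ outside $Z$. Here $C$ does not depend on $K$. By induction, $f(y)=\Psi_{j-1}(y^*)$ satisfies
\[
(f(y)-f(y'))^2\le C\rho_{j-1}\En(\psi;\Lambda(y,Cr)).
\]
Chains of at most $CK$ steps now give (ii).

For (i), write $x'-x$ as a sum of $K$ steps of length at most $r$. Apply Cauchy--Schwarz to this sum and to the average over $K^d$ cells. The boxes $\Lambda(y,Cr)$ have bounded overlap as $y$ runs over a grid of mesh $r$. This gives (i) with the constant $CK^{2-d}\rho_{j-1}$, which is at most $\rho_j$ because $d\ge3$.
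\end{proof}

We now fix $K\ge1200$ and absorb it into the constants. The next lemma finds, in a bad box that can be approached from outside, many bad cells that can be approached too.

\begin{lemma}\label{tree}
Let $x\in B_j$, and suppose that some $x'\notin B_j$ has $|x-x'|\le r_j$. Then there is a set $Y\subset\Lambda(x,7r_j)$ of $2^j$ bad cells, at mutual distances at least $7$, such that for all $\psi$ vanishing on $O$
\[
\sum_{y\in Y}(\psi_y-\Psi_j(x))^2\le A_j^2\,\En(\psi;\Lambda(x,10r_j)),\qquad A_j^2\le C\rho_0 .
\]
The set $Y$ belongs to a family of at most $C^{2^j}$ sets that depends only on $x$ and $j$.
\end{lemma}

\begin{proof}
For $j=0$ take $Y=\{x\}$ and $A_0=0$. Let $j\ge1$ and $r=r_{j-1}$. Choose $w\in\Lambda(x',r_j)$ with $\dist(w,B_{j-1})>100r$. Follow a chain from $w$ to a cell of $B_{j-1}\cap\Lambda(x,4r_j)$, and let $z_1$ be its first cell in $B_{j-1}$. Some $z\in B_{j-1}\cap\Lambda(x,4r_j)$ has $|z-z_1|>50r$. Follow a chain from $w$ to $z$ that avoids $\Lambda(z_1,25r)$, and let $z_2$ be its first cell in $B_{j-1}$. Both chains can be taken in $\Lambda(x,5r_j)$, with at most $C$ steps.

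By Lemma \ref{scales},
\[
(\Psi_{j-1}(z_i)-\Psi_j(x))^2\le C\rho_{j-1}\En(\psi;\Lambda(x,10r_j)).
\]
The induction hypothesis applies at $z_1$ and $z_2$, and the boxes $\Lambda(z_i,10r)$ are disjoint. The union of the two resulting sets therefore works with $A_j=A_{j-1}+C(2^j\rho_{j-1})^{1/2}$. These increments are summable. The number of possible outcomes is at most $\prod_{i\le j}(Cr_i)^{2d\cdot2^{j-i}}\le C^{2^j}$.
\end{proof}

\paragraph{The top scale.} The anchor forces $o\notin B_J$ and $\Psi_J(o)=0$. Suppose that $B_J$ contains no cell nearer to $o$ than $z$. Then
\begin{equation}\label{top}
\Psi_J(z)^2\le C\rho_J\En(\psi).
\end{equation}
To see this, apply Lemma \ref{scales}(i) on the grid $o+r_J\ZZ^d$ in the cube $\Lambda(o,|z-o|-1)$. The effective resistance between two points of a cube in $\ZZ^d$, $d\ge3$, is bounded, and $z$ is within $r_J$ of this grid.

If $B_J\neq\emptyset$, take $z\in B_J$ nearest to $o$. Lemma \ref{tree} and \eqref{top} give $2^J$ bad cells satisfying \eqref{exposed}, for a constant $A=A(d)$. By Proposition \ref{cost},
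\[
\PP(B_J\ne\emptyset\text{ for some }S\in\calS)\le V(C\eps(p))^{2^J}\to0\qquad(n\to\infty).
\]

\paragraph{The lower scales.} Suppose that $B_J=\emptyset$, so that \eqref{top} holds for every $z$. Fix a cell $x$. Let $j$ be the largest index with $\dist(x,B_j)\le200r_j$, if there is one. Then $x\notin B_{j+1}$. Lemma \ref{scales}(ii), summed over the higher scales, gives $\Psi_{j+1}(x)^2\le C\rho_j\En(\psi)$.

Take $w\in\Lambda(x,r_{j+1})$ with $\dist(w,B_j)>100r_j$. Follow a chain from $w$ towards a cell of $B_j$ near $x$, and stop at its first cell $z\in B_j$. Then $z\in\Lambda(x,2r_{j+1})$ and $\Psi_j(z)^2\le C\rho_j\En(\psi)$. Lemma \ref{tree} again yields \eqref{exposed}, now for $2^j$ bad cells. Put $\eps_m=\sum_{j\ge m}(C\eps(p))^{2^j}$. With probability at least $1-\eps_m-o(1)$,
\begin{equation}\label{far}
B_J=\emptyset\quad\text{and}\quad\dist(x,B_j)>200r_j\ \text{ for }m\le j\le J,\qquad\text{for all }S\in\calS .
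\end{equation}

\paragraph{The set $W(S)$.} If $B_J\ne\emptyset$ put $W(S)=\emptyset$. Otherwise call $x$ \emph{clear} if $\dist(x,B_j)>100r_j$ for all $j\le J$. Let $W(S)$ be the union of the giant components of $x^+$, over the clear cells $x$ that satisfy the hypotheses of Lemma \ref{cell}, with $O$ removed. This set decreases with $S$.

Let $v$ lie in the giant component of such a cell $x$. That component contains more than half of the scatterers of $x$, so $\psi$ takes values on both sides of $\psi_x$ on it. Hence $(\psi(v)-\psi_x)^2\le C_p\En(\psi;x^+)$. By Lemma \ref{scales}(ii) and \eqref{top}, for each $j\le J$,
\[
(\psi(v)-\Psi_j(x))^2\le C_p\En(\psi;\Lambda(x,8r_j)),\qquad\Psi_j(x)^2\le C\rho_j\En(\psi).
\]
Taking $j$ large proves (b). For (a), take $j=J$ and sum over $v$. Then apply to $\Psi_J$ the Poincar\'e inequality of the torus of cells, together with Lemma \ref{scales}(i). The overlaps cost a power of $r_J$, hence of $\log n$.

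For (c), assume \eqref{far} and start from $x$. For $j=m-1,\dots,0$, shift the current cell by $600r_je_1$ if it is within $200r_j$ of $B_j$. The current cell is outside $B_{j+1}$, so the nearby part of $B_j$ has diameter at most $100r_j$. After step $j$ its distance from $B_j$ thus exceeds $200r_j$, and later shifts total at most $r_j$. We end at a clear cell within distance $r_m$ of $x$. So $x$ is $m$-regular if $Q_x$ avoids the anchor.

For (d), use \eqref{far} with $m=0$ and $S=F$. A cell away from the anchor is good with probability at least $1-\eps_0-o(1)$, and $\eps_0\to0$ as $p\to0$. By (T1), at most $C(N/R^2)\sqrt R/p=CR^{-3/2}L^d$ lattice edges of a good cell lie on free loops. \qed

\section{Absence of mesoscopic loops}
From now on $p$ is fixed and small, and constants may depend on it. Constants $c_m,C_m$ may also depend on $m$. Lengths count lattice edges, and $o(\cdot)$ refers to $n\to\infty$.

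\begin{theorem}\label{meso}
We have
\[
\lim_{\ell\to\infty}\limsup_{n\to\infty}V^{-1}\,\EE\,\#\{\text{edges on free loops longer than }\ell\}=0 .
\]
The total length of the paths, divided by $dV$, tends to $\mm(p)$ in probability. Moreover $\mm(p)\to1$ as $p\to0$.
\end{theorem}

We shall often change the configuration inside a box $Q=Q_x$ that contains no absorbing vertex. Given the outside, each inside configuration has probability at least $c_m$. Cutting the rays at $Q$ and at the absorbing vertices leaves \emph{pieces} outside $Q$, which do not depend on the inside. An \emph{arm} is a piece with exactly one end on $Q$. If $x$ is $m$-regular, then at least three paths visit $Q$, so there are at least six arms.

The graph induced on $Q$ is $3$-edge-connected. We use two theorems about such graphs.
\begin{itemize}
\item Any three pairs of vertices can be joined by edge-disjoint paths \cite{Oka}. Hence any three disjoint pairs of boundary edges of $Q$ are linked in some inside configuration.
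\item Any two vertices can be joined by a path whose edges can be deleted without disconnecting the graph \cite{Mad}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{meso}]
Fix $m$ and $\eps>0$, and let $\rho$ be large in terms of both. For a directed lattice edge $z$, let $\beta$ consist of the $\ell$ edges of its ray that end with $z$, stopped if it reaches $O$. Reveal $G$ and $\beta$, and cut at both ends of $\beta$. Let $H$ be the union of the remaining paths. Call a scatterer \emph{tied} if it satisfies \eqref{tied} in $H$ for all $\psi$ vanishing on $O$.

Let $X$ be the set of tied scatterers within distance $\max_x\operatorname{diam}Q_x$ of $\beta$, so $|X|\le C_m\ell$. Let $n(z)$ count the passages at $X$ of the path that continues $z$; put $n(z)=0$ if $\beta$ closes up. Apply Lemma \ref{energy} to the forward half of $z$. The resulting $\psi$ has energy at most $4$, so $\sum_{v\in X}\psi(v)^2\le C_\rho+4\eps|X|$. By Cauchy--Schwarz,
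\begin{equation}\label{nz}
\EE\,n(z)\le C_m\ell\,(\sqrt\eps+C_\rho/\sqrt\ell).
\end{equation}

Let $\mathcal A_x$ be the event that $x$ is $m$-regular and some piece $P$ longer than $\ell$ has both ends on $Q=Q_x$. Take a configuration in $\mathcal A_x$ and an arm $P'$. Let $S\in\calS$ contain $P$ and $P'$, and take $v_0\in W(S)\cap Q$.

We build a new inside configuration in which every site of $Q$ is a scatterer. Link $P'$ to the first edge of $P$ along a path $\omega$ whose deletion leaves $Q$ connected. Pair the remaining half-edges arbitrarily. The last edge of $P$ now lies on a path. If a free loop visits $Q$, then by connectedness some site carries a passage of a free loop and a passage of a path, neither belonging to $\omega$. Merge the two. Repeat until no free loop visits $Q$.

Let $z$ be one of the first $\ell$ edges of $P$, in the new configuration. Then $\beta\subset P'\cup\omega\cup P$, and the continuation of $z$ returns to $Q$ at a site $v$. All edges of $Q$ outside $\omega$ belong to $H$, and so do the parts outside $Q$ of all old edges not in $S$. Hence the old energy of any $\psi$ is at most its energy in $H$ plus $C_m\En_H(\psi;Q)$. The same holds for local energies. Also $(\psi(v)-\psi(v_0))^2\le C_m\En_H(\psi;Q)$. Apply Theorem \ref{net}(b) at $v_0$, with $\eps/C_m$ in place of $\eps$. It shows that $v$ is tied if $\rho$ is large.

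So on an event of probability at least $c_m\PP(\mathcal A_x)$, there are $\ell$ edges $z$ for which $n(z)$ counts a passage in $Q_x$. A site lies in at most $C_m$ boxes $Q_x$. By \eqref{nz},
\[
\sum_x\PP(\mathcal A_x)\le C_mV(\sqrt\eps+C_\rho/\sqrt\ell).
\]
A free loop that visits $Q_x$ and is longer than $C_m\ell$ contains a piece longer than $\ell$. Letting $\ell\to\infty$, then $\eps\to0$, then $m\to\infty$ proves the first claim.

For fixed $\ell$, whether an edge lies on a loop of length at most $\ell$ is a local event. The fraction of such edges therefore converges in probability to the corresponding probability on $\ZZ^d$. Only $o(V)$ of them lie on loops that meet $O$. This proves the second claim. The third follows from Theorem \ref{net}(d).
\end{proof}

\section{Contacts between long loops}\label{s5}
Add each site to $O$ independently with probability $(\log n)^2/V$, and call the result $O_1$. Paths for the absorbing set $O_1$ are called \emph{coarse} and denoted $a,b$. With probability tending to one there are at most $(\log n)^C$ of them, and
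\begin{equation}\label{short}
\text{all coarse paths, and all loops avoiding $O_1$, have length at most }CV/\log n .
\end{equation}
Put $M=\sum_a|a|$. By Theorem \ref{meso}, $M/dV\to\mm(p)$ in probability.

A \emph{contact} is an ordered pair of passages at a scatterer outside $O_1$ that belong to distinct coarse paths. Let $Y_{ab}$ be the number of contacts of $a$ with $b$. Put $Y_{aa}=0$ and $Y=\sum_{a,b}Y_{ab}$.

\begin{theorem}\label{contacts}
We have
\[
\EE\sum_{a,b}\Big|Y_{ab}-Y\frac{|a||b|}{M^2}\Big|=o(V)\qquad\text{and}\qquad\lim_{\eps\to0}\limsup_{n\to\infty}\PP(Y\le\eps V)=0 .
\]
\end{theorem}

We shall attach to each edge the statistics of the coarse paths that its ray meets next. Nearby rays have nearly the same statistics (Lemma \ref{local}), and most pairs of rays come near each other (Lemma \ref{equi}).

\subsection{An equidistribution estimate}
Let $O'\supset O$ be obtained by adding at most $n^{1/10}$ sites, independently of the model. Paths for $O'$ are called \emph{fine}. Condition on $G$ and $O'$, and let $\Gamma$ be $G$ with the sites of $O'$ added as vertices. For a subgraph $H$ of $\Gamma$ put $W_H=W(S)\setminus O'$, where $S$ is the set of edges of $G$ not covered by $H$.

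Let $i$ be the fine path starting with a given half-edge. For each $H$ let $g$ be a function determined by $(i,H)$, supported on $W_H$ and bounded by $C_m$. Put $f_H=g-\bar g\mathbf 1_{W_H}$, with the constant $\bar g$ chosen so that $\sum_vf_H(v)\deg_H(v)=0$. For a path or loop $j$, let $f_H(j)$ be the sum of $f_H$ over its passages.

\begin{lemma}\label{equi}
If $H$ is the union of the fine paths other than $i$, then
\[
\EE\sum_{j\ne i}f_H(j)^2\le C_mV^{3/2}n(\log n)^C .
\]
\end{lemma}

\begin{proof}
Condition on $i$, and cut an edge $e$ of $\Gamma\setminus i$. The union $H_e$ of the paths other than $i$ is now $H$ if $e\in H$. It is $H\cup\gamma$ if $e$ lies on a free loop $\gamma$. Let $X_e$ be the sum of $f_{H_e}$ over the two paths traced from the cut.

Given $H_e$, Lemma \ref{energy} provides a function $\psi$ with energy at most $8$ in $H_e$. Removing an absorbing vertex of degree two from an edge at most doubles the energy of that edge. So the energy of $\psi$ on the edges of $G$ covered by $H_e$ is at most $16$. By Theorem \ref{net}(a),
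\[
|\EE[X_e\mid H_e]|=\Big|\sum_vf_{H_e}(v)\deg_{H_e}(v)(\psi(v)-\bar\psi)\Big|\le C_mV^{1/2}n(\log n)^C .
\]
Let $\tilde f(e)$ be the mean of $f_{H_e}$ over the two endpoints of $e$. Grouping the edges by the path or loop containing them gives
\[
\sum_e\tilde f(e)X_e=\sum_{j\ne i}f_H(j)^2+2\sum_\gamma f_{H\cup\gamma}(\gamma)^2 .
\]
The last sum is nonnegative, and $\tilde f(e)$ is determined by $H_e$. Take expectations.
\end{proof}

There are at most $Cn^{1/10}$ fine paths. Write $f^i$ for the function $f_H$ attached to $i$. Since $3/20<(d-2)/4$, Cauchy--Schwarz gives
\begin{equation}\label{equi2}
\EE\sum_i\sum_{j\ne i}|f^i(j)|\le C_m\,n^{3/20}\big(V^{3/2}n(\log n)^C\big)^{1/2}=o(V).
\end{equation}

\subsection{Profiles}
Let $\sigma$ be the permutation of the directed lattice edges that advances each ray by one step. Let $\bar e$ be the reversal of $e$. We define a vector $\xi(e)$ indexed by coarse paths. If the head of $e$ is a scatterer outside $O_1$, then $\xi_a(e)$ counts the passages of $a$ there, other than the one containing $e$. Otherwise $\xi(e)=0$. The \emph{profile} of $e$ is
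\[
\pi(e)=\pi^T(e)=\frac1T\sum_{s=0}^{T-1}\xi(\sigma^se).
\]
Note that $\pi(\bar e)=\pi(\sigma^{-T}e)$. We use the $\ell^1$ norm on profiles.

Fix $m$. Let $\lambda=\lceil\log n\rceil$, and consider the scales $T_k=\lceil Vn^{-1/10}\rceil\lambda^k$ for $1\le k\le\log n/(20\log\lambda)$. Complete $\pi^{T_k}(e)/(d-1)$ to a probability vector by one extra coordinate. Let $h_k$ be its entropy, averaged over $e$ and over the randomness. By concavity $h_k$ increases with $k$, and $0\le h_k\le C\log\log n$. The number of scales is much larger than $\log\log n$.

Call a segment of a ray between consecutive visits to $Q_x$ an \emph{excursion}. Each box has at most $C_m$ excursions. So we can choose a deterministic $T=T_k$ with two properties:
\begin{itemize}
\item $h_{k+1}-h_k=o(1)$;
\item the expected number of boxes $Q_x$ with an excursion of length in $(T/\lambda,T]$ is $o(V)$.
\end{itemize}

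The vector $\pi^{\lambda T}(e)$ is the mean of $\pi(\sigma^{sT}e)$ over $0\le s<\lambda$. The increment $h_{k+1}-h_k$ is the mean relative entropy of these vectors with respect to their mean. By Pinsker's inequality, their mean distance from it is $o(1)$. A shift by $s$ steps changes $\pi^{\lambda T}$ by at most $C|s|/(\lambda T)$. Hence, uniformly in $s\in\ZZ$,
\begin{equation}\label{flat}
\EE\sum_e\|\pi(e)-\pi(\sigma^se)\|\le V\Big(o(1)+\frac{C|s|}{\lambda T}\Big),\qquad\EE\sum_e\|\pi(e)-\pi(\bar e)\|=o(V).
\end{equation}

We now specify $O'$: add each site to $O_1$ independently with probability $1/(T\sqrt\lambda)$. With probability tending to one, at most $n^{1/10}$ sites have been added to $O$. For a fine or coarse path $i$, let $\pi(i)$ be the mean profile of its directed edges. Fine paths with length outside $[\eps T\sqrt\lambda,\,T\sqrt\lambda/\eps]$ have expected total length at most $C\eps V+o(V)$. Applying \eqref{flat} to the others and letting $\eps\to0$ gives
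\begin{equation}\label{flat2}
\EE\sum_{i\text{ fine}}\ \sum_{e\in i}\|\pi(e)-\pi(i)\|=o(V).
\end{equation}

For directed edges or fine paths $e,e'$, let
\[
D(e,e')=\sum_b|\pi_b(e)-\pi_b(e')|,
\]
where $b$ runs over the coarse paths containing neither $e$ nor $e'$.

\emph{Discard} a cell $x$ if $Q_x$ has an excursion of length in $(T/\lambda,T]$. Discard it also if $Q_x$ meets $O'$, or if a ray from $Q_x$ meets $O'$ within $C_mT/\lambda$ steps. The expected number of discarded cells is $o(V)$. Call $x$ \emph{kept} if it is $m$-regular and not discarded.

\begin{lemma}\label{local}
We have $\EE\sum_{x\text{ kept}}\sum_{e,e'}D(e,e')=o(V)$, where $e,e'$ run over the directed edges of fine paths with heads in $Q_x$.
\end{lemma}

\begin{proof}
Let $\delta_x$ be the maximum, over all inside configurations of $Q=Q_x$, of the sum of $\|\pi(z)-\pi(\bar z)\|$ over the edges $z$ at $Q$. Each inside configuration has probability at least $c_m$. So \eqref{flat} gives $\EE\sum_x\delta_x=o(V)$, the sum being over boxes disjoint from the anchor.

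Let $x$ be kept. The loop of $e$ meets $O'$, so not all its excursions are short. Within $C_mT/\lambda$ steps, and before meeting $O'$, the ray of $e$ therefore leaves $Q$ along an edge $u$ that begins an excursion longer than $T$. Then $\|\pi(e)-\pi(u)\|\le C_m/\lambda$. Define $u'$ from $e'$ in the same way. It remains to bound $D(u,u')$, and we may assume $u\neq u'$.

Consider the pieces of $Q$ for the absorbing set $O_1$. Define the profiles of $u$ and $u'$ with pieces in place of coarse paths, and let $\Delta$ be their difference. It does not depend on the inside of $Q$. In any inside configuration, $\pi_a(u)-\pi_a(u')$ is the sum of $\Delta(P)$ over the pieces $P$ of $a$.

If an inside configuration links $u$ to $u'$, then $\pi(u)$ and $\pi(\bar u')$ differ by a shift of at most $C_m$ steps. In every such configuration, therefore,
\begin{equation}\label{link}
\sum_a\Big|\sum_{P\subset a}\Delta(P)\Big|\le\delta':=\delta_x+C_m/T .
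\end{equation}
This controls the coarse paths that avoid $Q$.

Now let $P$ be a piece with an end on $Q$, other than the pieces beginning with $u$ and $u'$. There are at least six arms, so we can choose two arms $P',P''$ different from these three pieces. While keeping $u$ linked to $u'$, we may prescribe two more links.
\begin{itemize}
\item If $P$ has both ends on $Q$, we can form the coarse path $P'PP''$, and in another configuration the coarse path $P'P''$.
\item If $P$ is an arm, we can form each of $PP'$, $PP''$ and $P'P''$.
\end{itemize}
In both cases \eqref{link} gives $|\Delta(P)|\le2\delta'$. There are at most $C_m$ such pieces, so $D(u,u')\le C_m\delta'$.
\end{proof}

\subsection{Proof of Theorem \ref{contacts}}
For a fine path $i$ let $W_i=W_H$, where $H$ is the union of the other fine paths. Then $W_i\supset W(S)\setminus O'$ whenever $S\in\calS$ contains $i$. For each directed edge of $i$, with head in the cell $x$, select the first vertex of $W_i\cap Q_x$ in a fixed order, if there is one. A vertex is always selected when $x$ is kept. Let $g_i(v)$ be the number of edges that select $v$. This is a function of the kind allowed in Lemma \ref{equi}.

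For $j\ne i$ let $g_i(j)$ be the sum of $g_i$ over the passages of $j$. Let $w_i(j)$ be the number of passages of $j$ at $W_i$. Let $k_i$ be the number of directed edges of $i$ whose cell is not kept, so that $\EE\sum_ik_i\le(C\eps_m+o(1))V$. Lemma \ref{local} and \eqref{flat2} give
\[
\EE\sum_i\sum_{j\ne i}g_i(j)D(i,j)\le(C\eps_m+o(1))V .
\]
By \eqref{equi2} we may replace $g_i(j)$ here by $\bar g_iw_i(j)$. Since $\bar g_i\ge(2|i|-k_i)/(dV)$, we obtain
\begin{equation}\label{near}
\EE\sum_i\sum_{j\ne i}|i|\,w_i(j)D(i,j)\le(C\eps_m+o(1))V^2 .
\end{equation}

Fix a second parameter $m_0$. With probability at least $1-2\eps_{m_0}-o(1)$, half of the cells are $m_0$-regular. On this event, given fine paths $i$ and $i'$, take $S\in\calS$ containing both. There are at least $c_{m_0}V$ passages outside $S$ at vertices of $W(S)\setminus O'$. Each is counted by both $w_i$ and $w_{i'}$. If such a passage lies on the fine path $j$ and the coarse path $b$, then
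\[
D(i,i')\le D(i,j)+D(i',j)+\pi_b(i)+\pi_b(i').
\]
Average over these passages. By \eqref{short} the last two terms contribute $o(1)$. With \eqref{near} we get
\[
\EE\sum_{i,i'}|i||i'|D(i,i')\le\big(C\eps_{m_0}+C_{m_0}\eps_m+o(1)\big)V^2 .
\]

Each coarse path is a union of fine paths, and $\sum_{b\ne a}\big||a|\pi_b(a)-Y_{ab}\big|\le CT$. By convexity the same bound therefore holds for the expectation of
\[
\Sigma=\sum_{a,a',b}\big|\,|a'|Y_{ab}-|a|Y_{a'b}\big| .
\]
The terms with $b\in\{a,a'\}$, which $D$ omits, contribute $o(V^2)$ by \eqref{short}. The quantity $\Sigma$ does not involve $T$, $m$ or $m_0$. Letting $m\to\infty$ and then $m_0\to\infty$ gives $\EE\Sigma=o(V^2)$.

Put $Y_b=\sum_aY_{ab}$. Summing over $a'$ inside the absolute value gives $\sum_{a,b}|MY_{ab}-|a|Y_b|\le\Sigma$. Summing next over $b$, and using $Y_{ab}=Y_{ba}$, gives $\sum_a|MY_a-|a|Y|\le\Sigma$. Together these yield
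\[
\sum_{a,b}\big|Y_{ab}-Y|a||b|/M^2\big|\le2\Sigma/M .
\]
The left side is at most $CV$, and $M/dV\to\mm(p)>0$. This proves the first claim.

For the second, call $x$ eligible if $Q_x$ avoids the anchor and $O_1$, has six arms, and has no piece longer than $CV/\log n$. This does not depend on the inside of $Q_x$. For an eligible $x$, some inside configuration has a contact in $Q_x$. Indeed, make all sites scatterers, and take two configurations that match the arms differently. Pass from one to the other by reconnecting two passages at a time. Only a reconnection at a contact can change the matching of the arms.

Changing the inside of an eligible box changes $Y$ by at most $C_mV/\log n$. Hence, for large $n$,
\[
c_m\,\EE\big[\mathbf 1_{Y\le\eps V}\,\#\{x\text{ eligible}\}\big]\le\EE\big[\mathbf 1_{Y\le2\eps V}\,\#\{x:Q_x\text{ has a contact}\}\big]\le C_m\eps V .
\]
Half of the cells are eligible with probability at least $1-2\eps_m-o(1)$. So $\limsup_n\PP(Y\le\eps V)\le2\eps_m+C_m\eps$. Let $\eps\to0$ and then $m\to\infty$. \qed

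\section{Proof of the conjecture at small density}
We can now state and prove the main result.

\begin{theorem}\label{main}
For every $d\ge3$ there is $p_0>0$ such that the following holds for $p\in(0,p_0)$. We have $\mm(p)>0$, and $\mm(p)\to1$ as $p\to0$. For any sequence $\omega_n\to\infty$ with $\omega_n=o(V)$,
\[
\Big(\frac{\ell_i\,\mathbf 1_{\ell_i>\omega_n}}{dV}\Big)_{i\ge1}\Longrightarrow\mm(p)\cdot\PD(1/2)\qquad\text{in }\ell^1 .
\]
In particular Conjecture \ref{conj} holds for these $p$.
\end{theorem}

\begin{proof}
Let $P_1\ge P_2\ge\cdots$ be the lengths of the loops that meet $O_1$, divided by $M$. By Theorem \ref{meso} it suffices to show that $(P_i)\Rightarrow\PD(1/2)$ in $\ell^1$. For positive integers $n_1,\dots,n_k$ put
\[
q(n_1,\dots,n_k)=\EE\sum_{i_1,\dots,i_k\text{ distinct}}P_{i_1}^{n_1}\cdots P_{i_k}^{n_k}.
\]
Sample $\sum n_l$ edges of these loops independently and uniformly, and group them by loop. Then $q$ is the probability of a given partition with block sizes $n_l$.

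Let $k\ge2$. To a contact we attach two numbers $\alpha,\beta$. If its passages lie on different loops, these are the normalized lengths of the two loops. If they lie on one loop, these are the normalized lengths of the two arcs between them. Put
\[
\Phi=\tfrac12\big(\alpha^{n_1-1}\beta^{n_2-1}+\alpha^{n_2-1}\beta^{n_1-1}\big)\sum P_{i_3}^{n_3}\cdots P_{i_k}^{n_k},
\]
where the sum is over distinct loops that contain neither passage.

Reconnecting a contact gives a contact again, and preserves $M$ and the probability of the configuration. Each contact between two loops has two merging reconnections. Each contact within one loop has exactly one splitting reconnection. These moves are inverse to each other and preserve $\Phi$. By \eqref{short} they change $Y$ by $O(V/\log n)$. So for fixed $\eps>0$,
\[
2\,\EE\Big[\frac{1}{\max(Y,\eps V)}\sum_{\text{contacts between two loops}}\Phi\Big]=\EE\Big[\frac{1}{\max(Y,\eps V)}\sum_{\text{contacts within a loop}}\Phi\Big]+o(1).
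\]
Moving each passage within its coarse path changes $\Phi$ by $o(1)$. By Theorem \ref{contacts}, after letting $\eps\to0$, we may thus replace a uniform contact by two independent uniform edges. This gives
\[
2\,q(n_1,n_2,n_3,\dots,n_k)=\frac{(n_1-1)!\,(n_2-1)!}{(n_1+n_2-1)!}\,q(n_1+n_2,n_3,\dots,n_k)+o(1).
\]
Put $s=\sum n_l$ and $\theta=1/2$. By iteration, every subsequential limit of $q$ has the form $c_s\theta^k\prod_l(n_l-1)!$. These probabilities sum to one over the partitions of $\{1,\dots,s\}$. Hence
\[
q(n_1,\dots,n_k)\longrightarrow\frac{\theta^k\prod_l(n_l-1)!}{\theta(\theta+1)\cdots(\theta+s-1)} .
\]
This is the Ewens sampling formula. Convergence of all sampling probabilities is equivalent to convergence in law of the ranked frequencies in the product topology \cite{Kin}. So $(P_i)\Rightarrow\PD(1/2)$ in that topology. Both $(P_i)$ and the limit have sum one, so the convergence holds in $\ell^1$.
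\end{proof}

\section{Appendix}
\paragraph{Proof of Proposition \ref{apriori}(a).}
By Chernoff's bound, (T1) fails with probability at most $CL^de^{-c\sqrt R}$, which tends to $0$.

For (T2), let $\mathcal X$ be a set of lattice lines through $x^+$, and put $s=\min(|\mathcal X|,|\mathcal X^c|)$. Call a site mixed if it lies on a line of $\mathcal X$ and on a line of $\mathcal X^c$. Let $\mu$ be the fraction of mixed sites in $x^+$. For a uniform site, let $I_l$ indicate that its line in direction $l$ is in $\mathcal X$. The variable $I_l$ does not depend on the $l$th coordinate. The Efron--Stein inequality therefore gives
\[
\operatorname{Var}I_1\le\sum_{l\ge2}\EE(I_1-I_l)^2\le d\mu .
\]
Also $|\EE I_l-\EE I_1|\le\mu$. Hence $s\le C\mu L^{d-1}$, and there are at least $csL$ mixed sites. At least $csR$ of them are scatterers, except with probability $e^{-csR}$. There are at most $2(CL^{d-1})^s$ sets $\mathcal X$ for each $s$, and $R\gg\log L$. So with probability tending to one this holds for all $\mathcal X$.

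Given $Z$ and $Z'$, let $\mathcal X$ consist of the lines whose scatterers in $x^+$ all lie in $Z$. Let $u$ be the number of lines meeting both $Z$ and $Z'$; at least $u$ edges join $Z$ to $Z'$. Every mixed scatterer lies on such a line, and by (T1) a line has at most $CR$ scatterers in $x^+$. So $s\le Cu$. Finally $|Z|\le CR(|\mathcal X|+u)$ and $|Z'|\le CR|\mathcal X^c|$. This gives (T2).

For (T3), explore the ball of radius $h+1$ about a scatterer by scanning along lines up to the next scatterer. This takes at most $k=(2d)^{h+2}$ scans. For large $n$ we may ignore scans that wrap around the torus. Call a scan fresh if the scatterer it finds has a coordinate, in the direction of the scan, shared by no earlier scatterer.

While all scans are fresh, two discovered scatterers lie on a common line only if they are joined by a straight path of the explored tree. So the next scan cannot meet a discovered scatterer, and it fails to be fresh with probability at most $kp$. The ball is therefore a tree except with probability $2k^2p$, which is at most $p^{3/4}$ if $c_1$ is small. Markov's inequality gives (T3). \qed

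\paragraph{Proof of Proposition \ref{apriori}(b).}
Let $X$ be the set of scatterers in $\bigcup y_i^+$, and $X'$ the set of those in $\bigcup\Lambda(y_i,2)$. Condition on the pairings outside $X'$. Put $s=R^{161}$. At most $CkN/s$ loops have more than $s$ passages in $X'$.

Let $v\in X$ have a tree as its ball of radius $h$. Trace a ray from $v$, revealing passages as they are needed, until it returns to $v$ or has made $s$ passages in $X'$. Let $u_l$ be the expected number of steps from depth $l$ to depth $l-1$. Let $u_{h+1}\le s$ be the expected number of entries into the ball.

Consider a vertex of depth $l$, and let $a$ count the arrivals at it from the side away from $v$. The ray leaves it towards $v$ at most once. This happens either at the first visit, with conditional probability $1/(2d-1)\le1/5$, or when $a\ge2$. So it has probability at most
\[
\tfrac15\PP(a\ge1)+\PP(a\ge2)\le\tfrac35\EE a .
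\]
Hence $u_l\le\frac35u_{l+1}$, and the ray returns to $v$ with probability at most $(3/5)^hs$.

By (T3), the expected number of loops meeting $X$ is thus at most
\[
CkN\big(s^{-1}+p^{1/2}+(3/5)^hs\big)\le CkN/s .
\]
This number is a function of at most $CkN$ independent pairings, and each of them can change it by at most $d$. McDiarmid's inequality completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{AB} T.~van Aardenne-Ehrenfest and N.~G.~de Bruijn, Circuits and trees in oriented linear graphs, {\it Simon Stevin} {\bf 28} (1951).
\bibitem{BeU} C.~Benassi and D.~Ueltschi, Loop correlations in random wire models, arXiv:1807.06564.
\bibitem{BU} V.~Betz and D.~Ueltschi, Spatial random permutations and Poisson--Dirichlet law of cycle lengths, arXiv:1007.2224.
\bibitem{BKLM} J.~E.~Bj\"ornberg, M.~Kotowski, B.~Lees and P.~Mi\l o\'s, The interchange process with reversals on the complete graph, {\it Electron. J. Probab.} {\bf 24} (2019).
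\bibitem{DMZZ} P.~Diaconis, E.~Mayer-Wolf, O.~Zeitouni and M.~P.~W.~Zerner, The Poisson--Dirichlet law is the unique invariant distribution for uniform split-merge transformations, {\it Ann. Probab.} {\bf 32} (2004).
\bibitem{EGH} D.~Elboim, A.~Gloria and F.~Hern\'andez, Diffusivity of the Lorentz mirror walk in high dimensions, arXiv:2505.01341.
\bibitem{ES} D.~Elboim and A.~Sly, Infinite cycles in the interchange process in five dimensions, preprint (2022).
\bibitem{GUW} C.~Goldschmidt, D.~Ueltschi and P.~Windridge, Quantum Heisenberg models and their probabilistic representations, arXiv:1104.0983.
\bibitem{GLU} S.~Grosskinsky, A.~A.~Lovisolo and D.~Ueltschi, Lattice permutations and Poisson--Dirichlet distribution of cycle lengths, {\it J. Stat. Phys.} {\bf 146} (2012).
\bibitem{HLT} Y.~Hu, R.~Lyons and P.~Tang, A reverse Aldous/Broder algorithm, arXiv:1907.10196.
\bibitem{Kin} J.~F.~C.~Kingman, The representation of partition structures, {\it J. London Math. Soc.} {\bf 18} (1978).
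\bibitem{KV} C.~Kipnis and S.~R.~S.~Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, {\it Comm. Math. Phys.} {\bf 104} (1986).
\bibitem{LJ} Y.~Le Jan, Markov loops, complex free field and Eulerian circuits, arXiv:1405.2879.
\bibitem{LS} R.~Lyons and O.~Schramm, Indistinguishability of percolation clusters, {\it Ann. Probab.} {\bf 27} (1999).
\bibitem{Mad} W.~Mader, Paths in graphs, reducing the edge-connectivity only by two, {\it Graphs Combin.} {\bf 1} (1985).
\bibitem{NCSOS} A.~Nahum, J.~T.~Chalker, P.~Serna, M.~Ortu\~no and A.~M.~Somoza, Length distributions in loop soups, {\it Phys. Rev. Lett.} {\bf 111} (2013).
\bibitem{Oka} H.~Okamura, Multicommodity flows in graphs II, {\it Japan. J. Math.} {\bf 10} (1984).
\bibitem{OAI} OpenAI, Spontaneous magnetization in the quantum Heisenberg ferromagnet, preprint (2026), github.com/openai/math.
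\bibitem{Rath} B.~R\'ath, A short proof of the phase transition for the vacant set of random interlacements, {\it Electron. Commun. Probab.} {\bf 20} (2015).
\bibitem{RC} Th.~W.~Ruijgrok and E.~G.~D.~Cohen, Deterministic lattice gas models, {\it Phys. Lett. A} {\bf 133} (1988).
\bibitem{Sch} O.~Schramm, Compositions of random transpositions, {\it Israel J. Math.} {\bf 147} (2005).
\bibitem{Tao} T.~Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, {\it Forum Math. Pi} {\bf 4} (2016).
\bibitem{Z} M.~P.~W.~Zerner, Infinite light rays and infinite clusters with infinitely many pivots, arXiv:2610.12460.
\end{thebibliography}
\end{document}
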